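\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\bp}{\mathbf p}
\newcommand{\Hm}{\operatorname{Hm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wn}[1]{\|#1\|_*}
\title{Prescribed degenerate singularities at all singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
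\begin{abstract}
Consider a function on a compact domain in $\R^{n+1}$, $n\ge2$, which has the boundary as its regular zero set and has isolated analytic critical points, each with at least two negative Hessian directions. We prove that it is topologically equivalent to the arrival time of a mean curvature flow starting from an isotopic mean convex domain. The flow has exactly one singular point for each critical point, in a prescribed position. Where the function has the form $-|z|^2+P(y)$, with $P$ homogeneous of degree at least three, the leading deviation of the flow from the cylinder is the Hermite polynomial of $P$. No symmetry is assumed. In $\R^3$ this gives connected flows of any genus with degenerate neckpinches of arbitrary orders at successive times.
\end{abstract}
\subjclass[2020]{53E10}
\keywords{Mean curvature flow, arrival time, degenerate neckpinches}
\maketitle

\section{Introduction}\label{sec:intro}

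Let $K\subset\R^{n+1}$ be a compact domain whose boundary has positive mean curvature. Under the mean curvature flow
\[
 (\partial_tx)^\perp=\vec H
\]
the boundary moves inward and sweeps out $K$. The whole evolution, including its passage through singularities, is recorded by the \emph{arrival time} $u:K\to[0,\infty)$. The domain at time $t$ is $K_t=\{u\ge t\}$, and the singular points of the flow are the critical points of $u$.

Many restrictions on $u$ are known. By White \cite{Wh00,Wh03,Wh15}, the tangent flows at singular points are round spheres and cylinders of multiplicity one. Colding--Minicozzi \cite{CM16} showed that $u$ is twice differentiable, and that its Hessian has at least two negative eigenvalues at every critical point. White \cite{Wh13} related the singularities to changes of topology. Sun--Wang--Xue \cite{SWX} proved that a nondegenerate cylindrical singularity acts on the topology like a Morse critical point, and Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} proved that a generic mean convex flow has only such singularities and round points. Bamler--Schulze--Wang \cite{BSW} approximate any arrival time by Morse functions with indices at least two. For mean convex surfaces in $\R^3$, the singular set is now known to consist of finitely many points and closed curves \cite{Str}.

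The converse question, which singular behavior actually occurs, has mostly been studied at the first singular time. Altschuler--Angenent--Giga \cite{AAG} found a degenerate neckpinch, and Angenent--Vel\'azquez \cite{AV} constructed rotationally symmetric ones of every order $m\ge3$. Lee--Zhao \cite{LZ} and Chen--Lee--Sun--Zhao \cite{CLSZ} prescribed the tangent flow of a closed flow, the latter also with first-order asymptotics. Chen \cite{Ch2} realized every finite subset of $\R^3$ as the first singular set of a torus. Tsiamis \cite{Ts} realized arbitrary closed subsets of a linear subspace after perturbing the ambient metric.

The work closest to ours is \cite{Ch1}. There Chen constructs a rotationally symmetric sphere in $\R^3$ with one neckpinch of order three at each of its first $N$ singular times. The Sturmian theorem is used to exclude other singularities, so the method depends on the symmetry.

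We prescribe the entire singular history of a flow, in every dimension and without symmetry. Let $\Omega\subset\R^{n+1}$ be a compact domain with smooth boundary. We call a smooth function $f:\Omega\to[0,\infty)$ \emph{admissible} if $0$ is a regular value, $f^{-1}(0)=\partial\Omega$, and $f$ has finitely many critical points, at each of which
\begin{itemize}
\item $f$ is real analytic in some local coordinates, and
\item the Hessian of $f$ has at least two negative eigenvalues.
\end{itemize}
The second condition is the one that every arrival time satisfies. The critical points may be arbitrarily degenerate in the remaining directions, and critical values may coincide.

\begin{theorem}\label{thm:main}
Let $n\ge2$, let $f$ be admissible on $\Omega$, and assign distinct points $x_q\in\R^{n+1}$ to the critical points $q$ of $f$. Then there are a smooth strictly mean convex domain $K$ ambient isotopic to $\Omega$, a homeomorphism $h:\Omega\to K$, and a continuous strictly increasing function $\psi$ such that the arrival time of $K$ satisfies
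\[
 u\circ h=\psi\circ f .
\]
Moreover $h(q)=x_q$, and the points $x_q$ are exactly the singular points of the flow.
\end{theorem}

The asymptotics can be prescribed at the same time. For a homogeneous polynomial $P$ on $\R^k$, let $\Hm_P=e^{-\Delta}P$ be the Hermite polynomial with leading term $P$.

\begin{theorem}\label{thm:asymptotics}
Suppose that near some of the critical points $q$ we are given coordinates $(y,z)\in\R^k\times\R^{n+1-k}$, $1\le k\le n-1$, in which
\[
 f=f(q)-|z|^2+P(y),
\]
where $P$ is homogeneous of degree $m\ge3$. The data $k,m,P$ may depend on $q$. Then $K$ in Theorem~\ref{thm:main} can be chosen as follows. At each such $x_q$, with $T=u(x_q)$ and $\tau=-\log(T-t)$, the rescaled flow is, in suitable orthonormal coordinates, the graph over $\R^k\times S^{n-k}(\sqrt{2(n-k)})$ of
\begin{equation}\label{eq:asymptotics}
 a\,e^{(1-m/2)\tau}\Hm_P(y)+o\big(e^{(1-m/2)\tau}\big),\qquad a=a_q>0,
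\end{equation}
in $C^4_{\rm loc}$ as $\tau\to\infty$. The nondegenerate maxima of $f$ become round points.
\end{theorem}

For $k=1$ and $P=y^m$, \eqref{eq:asymptotics} is the expansion of \cite{AV}, and we speak of a neckpinch of order $m$. Whenever $P$ takes a negative value, the singularity is of Type~II (Remark~\ref{rem:typeII}).

\begin{corollary}\label{cor:R3}
Let $\Omega\subset\R^3$ be an embedded handlebody of genus $g$, and let $m_1,\dots,m_J\ge3$ be integers of which exactly $g$ are even. Then $\Omega$ is isotopic to a mean convex domain whose flow remains connected and has exactly $J+1$ singular points, at distinct times. In order of time, they are neckpinches of orders $m_1,\dots,m_J$, followed by a round point.
\end{corollary}

Taking $g=0$ and all $m_i=3$ gives the singular history of \cite{Ch1}, though not its symmetry or its finer estimates. In higher dimensions, Theorem~\ref{thm:main} realizes every handle decomposition with handles of index at most $n-1$. It also realizes every isolated analytic singularity $W(y)$ in at most $n-1$ variables, through the germ $-|z|^2+W(y)$, at any stage of the flow.

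We prescribe the order of the singular times and their coincidences, but not their values. Nonisolated singularities are not treated, and all the cylindrical singularities we construct are degenerate.

\subsection{Proof ideas}

As in \cite{Ch1}, we build the initial domain from the last singular time to the first, on successively smaller scales, and select all parameters at the end by one topological argument. At each step we attach a thin neighborhood of a sheet of dimension at most $n-1$, in the spirit of Lawson--Michelsohn \cite{LM}. The difficulty is to show that the sheet disappears through exactly one singular point.

Two maximum principles take the place of the Sturmian theorem. Both use that $|\nabla u|=1/H$ is a strict subsolution of the linearized equation. The first shows that a quantitative transversality to a vector field $X$ persists for a time depending only on $X$, however thin the domain is. It is related to the gradient estimates of Ecker--Huisken \cite{EH}, but $X$ need not be a Killing field. The second shows that monotonicity of $u$ along a nearly cylindrical region persists, up to an exponentially small error, even through singularities. Together with a box argument at the center of the sheet, they produce a vector field along which both $u$ and $f$ increase. Its trajectories define $h$.

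A general analytic germ $W$ is first replaced by $|y|^{2M}W$. This preserves its topological type and, for large $M$, makes the linearized flow accurate enough to detect all of its relevant terms.

Section~\ref{sec:prelim} contains the linear estimates, the maximum principles and this reduction. Section~\ref{sec:construction} contains the construction and the proofs of the theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mean convex flow}

Domains are compact with smooth boundary, and may be disconnected or empty. Mean convex means $H>0$. We give the set of domains the topology of smooth convergence. We use the following facts.

\begin{enumerate}
\item[(M1)] Inclusions of domains are preserved by the flow, and $|\nabla u|\le1/\min_{\partial K}H$; see \cite{ES,Wh00}. In particular $u$, extended by zero, depends continuously on $K$ in the supremum norm.
\item[(M2)] The function $u$ is $C^{1,1}$, is twice differentiable everywhere, and is smooth away from its critical points. At a critical point, $D^2u$ is a negative multiple of an orthogonal projection of rank at least two \cite{CM16}. At a regular point, $\nu=\nabla u/|\nabla u|$ is the inward normal of $\partial K_t$ and $H=1/|\nabla u|$.
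\item[(M3)] We call $K$ \emph{$\alpha$-noncollapsed} if every boundary point has interior and exterior tangent balls of radius $\alpha/H$. The same then holds at all regular points of the flow, and $|\nabla A|\le C(\alpha)\max\{H^2,t^{-1}\}$ there \cite{HK}.
\end{enumerate}

\begin{lemma}\label{lem:convergence}
Suppose that the arrival times of mean convex domains $K^i$ converge uniformly to that of $K$. Then the flows converge smoothly near every regular point in $\Int K$.
\end{lemma}
\begin{proof}
Near such a point, $\partial K^i_t$ lies between $\partial K_{t\pm\eta_i}$, where $\eta_i\to0$. One-sided minimization \cite{Wh00} bounds its area in small balls by that of $\partial K_t$, up to $o(1)$. The Gaussian density ratios at a small fixed scale are therefore close to one, and the local regularity theorem \cite{Wh05} applies.
\end{proof}

\subsection{Rescaling and Hermite modes}

Write $\R^{n+1}=\R^k_y\times\R^j_z$ with $k\ge1$ and $j\ge2$. Put $\rho=\sqrt{2(j-1)}$ and $\jb y=(1+|y|^2)^{1/2}$. Given $T>0$, set
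\[
 \lambda=\sqrt{T-t},\qquad \tau=-\log(T-t),\qquad \widehat K_\tau=\lambda^{-1}K_t .
\]
Let $U\subset\R^k$ be a ball and $v$ a function on $U\times S^{j-1}$. A set is \emph{the graph of $v$ over $U$} if the tube
\[
 \{(y,z):y\in U,\ |z|\le\rho+v(y,z/|z|)\}
\]
is a component of its intersection with $U\times\R^j$. Statements about later times then refer to the part of the flow inside this tube. Since $K_t$ decreases, that part does not interact with the other components over $U$.

We write $\|v\|$ for the $C^{4,1/2}$ norm and $\|v\|_y$ for this norm over $B_2(y)$. Pseudolocality, interior estimates and uniqueness of the shrinking cylinder give the following standard fact; see \cite[Thm.~1.5]{INS}, \cite{EH} and \cite[Thm.~2.4]{SX}.
\begin{enumerate}
\item[(M4)] Given $L,\varepsilon_1>0$, there are $\varepsilon_0,D_0>0$ with this property. If $\widehat K_\tau$ is a graph over $B_{D_0}(y_0)$ with norm at most $\varepsilon_0$, then for $0\le s\le L$ the set $\widehat K_{\tau+s}$ is a smooth graph over $B_2(e^{s/2}y_0)$ with norm at most $\varepsilon_1$.
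\end{enumerate}

The equation for the graph function has the linearization $v_\tau=\cL v$, where
\[
 \cL=\Delta_y-\tfrac12y\cdot\nabla_y+\rho^{-2}\Delta_{S^{j-1}}+1 .
\]
This operator is self-adjoint for the weight $e^{-|y|^2/4}$. Its eigenfunctions are products of Hermite polynomials of degree $d$ and spherical harmonics of degree $l$, with eigenvalues $1-d/2-l(l+j-2)/\rho^2$.

Fix a real number $N>0$ and put $\mu=1-N/2$. Let $E$ be the span of the eigenfunctions with eigenvalue greater than $\mu$, and let $\Pi$ be the orthogonal projection onto $E$. Elements of $E$ have degree less than $N$ in $y$. Define
\[
 \wn w=\sup_y\,\jb y^{-N}\|w\|_y .
\]
The next estimate is of a type used in \cite{Ve,BK}.

\begin{lemma}\label{lem:linear}
If $\Pi w=0$, then $\wn{e^{s\cL}w}\le Ce^{\mu s}\wn w$ for $s\ge2$, where $C$ is independent of $s$.
\end{lemma}
\begin{proof}
By smoothing over one unit of time, it suffices to bound $|e^{s\cL}w|$ for $s\ge1$. If $|y|\ge e^{s/2}$, Mehler's formula gives
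\[
 |e^{s\cL}w|\le Ce^s(e^{-s/2}|y|)^N\wn w=Ce^{\mu s}|y|^N\wn w .
\]
Otherwise put $s'=\max\{1,2\log|y|\}\le s$. Since $e^{-s'/2}|y|\le1$, the kernel of $e^{s'\cL}$ at $y$ has Gaussian $L^2$ norm at most $Ce^{s'}$. Hence
\[
 |e^{s\cL}w|\le Ce^{s'}\|e^{(s-s')\cL}w\|_{L^2}\le Ce^{s'+\mu(s-s')}\wn w\le Ce^{\mu s}\jb y^N\wn w.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:step}
Given $L$, there are $\varepsilon_0,c,C>0$ with the following property. Let $\bar v$ be defined on $\R^k\times S^{j-1}$, with $\|\bar v\|\le\varepsilon_0$. Suppose that $\widehat K_\tau$ is the graph of $\bar v$ over $B_D(y_0)$, where $D\ge C$, and that $\|\bar v\|\le\varepsilon\le\varepsilon_0$ over this ball. Then for $0\le s\le L$ the set $\widehat K_{\tau+s}$ is the graph over $B_2(e^{s/2}y_0)$ of a function $v$ with
\[
 \|v-e^{s\cL}\bar v\|_{e^{s/2}y_0}\le C(\varepsilon^2+e^{-cD}).
\]
\end{lemma}
\begin{proof}
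By a translation we may take $y_0=0$. Multiply $\bar v$ by a cutoff that equals one on $B_{D/2}$ and is supported in $B_D$. This changes $e^{s\cL}\bar v$ by $O(e^{-cD})$ over $B_2$.

In unrescaled variables the graph equation is uniformly parabolic on the time interval in question. By Schauder theory and the implicit function theorem, the cut-off data have a solution $v'$ on the whole cylinder, which depends smoothly on the data. So $v'$ differs from the linear solution by $O(\varepsilon^2)$.

By (M4), the flow is a graph of bounded norm over the unrescaled region corresponding to $B_{D/2}$. There $v-v'$ vanishes initially and solves a linear uniformly parabolic equation with bounded coefficients. Comparison with $C\exp(Ct+\jb y-D/2)$, followed by local Schauder estimates, bounds it by $O(e^{-cD})$ over $B_2$.
\end{proof}

\subsection{Two maximum principles}

Put $p=|\nabla u|=1/H$. At regular points define
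\[
 \cD\phi=H^{-1}(\partial_t-\Delta-|A|^2)(H\phi)=(\partial_t-\Delta)\phi+2p^{-1}\nabla^\top p\cdot\nabla^\top\phi .
\]
Here $\partial_t$ follows the normal trajectories, and $\Delta,\nabla^\top$ are taken on $\partial K_t$. We have $\cD1=0$, $\cD u=1$ and $\cD p=-|A|^2p$. If $G$ is convex and increasing with $G(0)=0$, it follows that
\begin{equation}\label{eq:DG}
 \cD G(p)=-|A|^2pG'(p)-G''(p)|\nabla^\top p|^2\le-|A|^2G(p).
\end{equation}
For a vector field $X$ on $\R^{n+1}$ we have $H\,X\cdot\nabla u=X\cdot\nu$. Since $(\partial_t-\Delta)\nu=|A|^2\nu$,
\begin{equation}\label{eq:DX}
 |\cD(X\cdot\nabla u)|\le C_n\big(|DX||A|+|D^2X|\big)p .
\end{equation}

\begin{lemma}\label{lem:minimum}
Let $U\subset\Int K$ be open, and let
\[
 \phi=X\cdot\nabla u+\phi_0-\phi_1p-\phi_2G(p),
\]
where $X$ and the $\phi_i$ are $C^1$, $\phi_1>0$, and $G$ is smooth with $G(p)=O(p^2)$. If $\cD\phi>0$ at the regular points of $U\cap\{u\le s\}$, then the minimum of $\phi$ on $\overline U\cap\{u\le s\}$ is attained on $\partial U$.
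\end{lemma}
\begin{proof}
At a regular minimum point in $U$ we would have $\cD\phi\le0$. Let $x\in U$ be a critical point, and let $e$ be a unit vector with $D^2u(x)e=-ce$, $c>0$. For small $t>0$ we have $u(x\pm te)<u(x)$ and $\nabla u(x\pm te)=\mp cte+o(t)$. Thus
\[
 \phi(x+te)+\phi(x-te)-2\phi(x)=-2c\phi_1(x)t+o(t)<0,
\]
and $x$ is not a minimum point.
\end{proof}

\begin{lemma}\label{lem:transverse}
There are $c_X,b_X>0$, depending only on $n$ and on a bound for $\|X\|_{C^2(K)}$, with the following property. Put $G(p)=c_Xp^2/(1+2c_Xp)$. Let $s\le1/b_X$ and let $U\subset\Int K$ be open. If
\[
 X\cdot\nabla u>G(p)\qquad\text{on }\partial U\cap\{u\le s\},
\]
then $X\cdot\nabla u>0$ on $\overline U\cap\{u\le s\}$.
\end{lemma}

On $\partial K$ the hypothesis reads
\begin{equation}\label{eq:transverse}
 X\cdot\nu>\frac{c_X}{H+2c_X}.
\end{equation}
It holds if $X\cdot\nu>1/2$ or $X\cdot\nu>c_X/H$.

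\begin{proof}
The function $G$ is convex. For small $\eta>0$, the function
\[
 \phi=X\cdot\nabla u-e^{-b_Xu}\big(G(p)+\eta+\eta p\big)
\]
is nonnegative on $\partial U\cap\{u\le s\}$. By \eqref{eq:DG} and \eqref{eq:DX},
\[
 p^{-1}\cD\phi\ge-C(1+|A|)+\frac{c_X\,(b_X+|A|^2)}{e\,(H+2c_X)} .
\]
Since $H\le\sqrt n|A|$, we have $(1+|A|)(H+2c_X)\le(\sqrt n+1)|A|^2+C(c_X)$. So $\cD\phi>0$ if we take first $c_X$ and then $b_X$ large. Lemma~\ref{lem:minimum} gives $\phi\ge0$.
\end{proof}

\begin{lemma}\label{lem:local}
Given $\alpha>0$, there are $\varepsilon_0,c_0,C_0>0$ with the following property. Suppose that a time slice of an $\alpha$-noncollapsed flow is a graph over $B_D(0)$, $D\ge C_0$, with norm at most $\varepsilon_0$. Let $e\in\R^k$ be a unit vector, and suppose that $e\cdot\nabla u\ge\eta$ on the boundary hypersurface of this tube. Then at all points of the solid tube with $y=0$,
\[
 |\nabla u|\le C_0,\qquad e\cdot\nabla u\ge\eta-C_0e^{-c_0D}.
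\]
\end{lemma}
\begin{proof}
Shift time so that the slice is at time zero, and let $U$ be the interior of the tube over $B_{D/2}$. An interior tangent ball of radius $\alpha p$ must fit in the tube, so $p\le C$ on $U$. Integrating in a $z$-direction gives $u\le C$. Also $|\nabla^\top p|=|\nabla^\top H|/H^2\le C$, by (M4) for $t\le1/2$ and by (M3) afterwards. Let $C_1\ge1$ bound these three quantities. Put
\[
 \omega=\exp\big(bu+c(\jb y-D/2)\big),\qquad \Theta=\omega(2C_1-p),\qquad c=\frac1{4nC_1^2}.
\]
Then $\cD\omega\ge\omega(b-C-2cC_1/p)$. Using $|A|^2p\ge1/(np)$, we obtain
\[
 \cD\Theta=(2C_1-p)\cD\omega+\omega|A|^2p+2\nabla^\top\omega\cdot\nabla^\top p
 \ge\omega\Big(C_1b-C+\frac1{np}-\frac{4cC_1^2}{p}\Big),
\]
which is positive for large $b$. By \eqref{eq:DX}, $\cD(e\cdot\nabla u)=0$.

The function $\phi=e\cdot\nabla u+2\Theta$ is at least $\eta$ on the initial hypersurface. Where $|y|=D/2$ it is at least $-C_1+2C_1\ge\eta$. Lemma~\ref{lem:minimum} gives $\phi\ge\eta$ on $U$, and $\Theta\le Ce^{-cD/2}$ at $y=0$.
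\end{proof}

\subsection{Equivalence of functions}

\begin{lemma}\label{lem:equivalence}
Let $\mathcal C$ be a compact manifold with boundary and $Q\subset\Int\mathcal C$ a finite set. Let $f_0,f_1\in C^1(\mathcal C)$ agree on $Q\cup\partial\mathcal C$. Suppose that a smooth vector field $Y$ on $\mathcal C\setminus Q$, transverse to $\partial\mathcal C$, satisfies $Yf_0>0$ and $Yf_1>0$. Then $f_1\circ h=f_0$ for a homeomorphism $h$ of $\mathcal C$ that fixes $Q\cup\partial\mathcal C$ pointwise.
\end{lemma}
\begin{proof}
Outside any neighborhood of $Q$, both functions increase along trajectories at a definite rate per unit length. Hence each end of a maximal trajectory converges to a point of $Q\cup\partial\mathcal C$, and $f_0,f_1$ map the trajectory onto the same interval. Let $h(x)$ be the point on the trajectory of $x$ at which $f_1=f_0(x)$, and let $h$ fix $Q$. This is a bijection, and it is continuous off $Q\cup\partial\mathcal C$ by the implicit function theorem.

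If $x'\to x\in Q\cup\partial\mathcal C$, then $f_1$ changes by $o(1)$ along the arc from $x'$ to $h(x')$. This arc therefore cannot cross a fixed small spherical shell about $x$, and $h(x')\to x$.
\end{proof}

We call a smooth function $W$ near $0\in\R^k$ a \emph{model} if there are integers $m$ and $m_1\ge0$ with
\begin{equation}\label{eq:model}
 W=O(|y|^m),\qquad |\nabla W|\ge c|y|^{m+m_1-1},\qquad m\ge4m_1+3 .
\end{equation}
A homogeneous polynomial of degree $m\ge3$ with an isolated critical point is a model with $m_1=0$.

\begin{lemma}\label{lem:flatten}
To prove Theorems~\ref{thm:main} and~\ref{thm:asymptotics}, we may assume that near each critical point there are coordinates $(y,z)\in\R^k\times\R^j$, $j\ge2$, in which
\begin{equation}\label{eq:chart}
 f=f(q)-|z|^2+W(y),
\end{equation}
where either $k=0$ or $W$ is a model.
\end{lemma}
\begin{proof}
No change is needed at the points specified in Theorem~\ref{thm:asymptotics}. At the others, the splitting lemma gives \eqref{eq:chart}, with $j$ the index and $W$ analytic. Suppose $k\ge1$. Since the critical point is isolated, \L ojasiewicz's inequality gives $|\nabla W|\ge c|y|^{m_1-1}$ for some integer $m_1\ge1$. Fix an integer $M$ with $2M\ge4m_1+3$. We claim that for small $y\ne0$,
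\begin{equation}\label{eq:curve}
 \nabla W+bWy\ne0\quad(b\ge0),\qquad
 |\nabla W|\le3\,\big|\nabla W+2MWy/|y|^2\big| .
\end{equation}

By the curve selection lemma \cite{BM}, it suffices to check this along an analytic arc from the origin, which we parametrize by $t=|y|$. If $W\equiv0$ on the arc, both statements are clear. Otherwise $tW'/W$ tends to a positive limit. Then $(\nabla W+bWy)\cdot y'=W'+btW\ne0$. Taking $b=2M/t^2$ and using $|y'|\to1$ gives $|\nabla W+2MWy/t^2|\ge2M|W|/t$ for small $t$. The triangle inequality now gives the second statement.

By \eqref{eq:curve}, $|y|^{2M}W$ is a model with $m=2M$. Let $g$ be a nondecreasing function, equal to $t^{2M}$ near zero and to one outside a small interval. Let $\chi(z)$ be a cutoff with small support, equal to one near zero. In the chart, replace $f$ by
\[
 \hat f=f(q)-|z|^2+\big[1-\chi(z)(1-g(|y|))\big]W(y).
\]
For $y\ne0$, every convex combination of $\nabla_yf$ and $\nabla_y\hat f$ is a positive multiple of some $\nabla W+bWy$ with $b\ge0$. For $y=0$ the two gradients agree. So, away from the critical points of $f$, the gradients are nonzero and never opposite. Lemma~\ref{lem:equivalence} applies with $Y=\nabla f/|\nabla f|+\nabla\hat f/|\nabla\hat f|$.
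\end{proof}

\section{The construction}\label{sec:construction}

We begin with a box argument that produces one singularity with a given model. We then attach the corresponding sheet to a mean convex domain. An induction over the critical values, followed by Brouwer's theorem, completes the proof.

\subsection{The local box argument}\label{sec:box}

Fix a model $W$ and $\alpha>0$, and put
\[
 N=m+2m_1+\tfrac12,\qquad \gamma=\big(m_1+\tfrac98\big)^{-1}.
\]
By \eqref{eq:model}, for all sufficiently small $\kappa>0$ we have
\begin{equation}\label{eq:exponents}
 \gamma(2m-N)>2+4m\kappa,\qquad
 \gamma(N-m-m_1+1)>1+\kappa,\qquad
 \gamma(m_1+1)<1-\kappa .
\end{equation}
Fix such a $\kappa<\gamma/2$ for which $\cL$ has no eigenvalue in $(\mu,\mu+\kappa]$. For $a\in[T,1]$, define the following functions of $\lambda=\sqrt{T-t}$:
\[
 R=\lambda^{\gamma-1},\qquad D=\lambda^{-\kappa},\qquad \beta=a\lambda^{N-2-\kappa}.
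\]
Let $W_*$ be the Taylor polynomial of $W$ of degree less than $N$. The function
\[
 v^*(y,\tau)=a\lambda^{-2}\big(e^{-\lambda^2\Delta}W_*\big)(\lambda y)
\]
lies in $E$ and solves $v^*_\tau=\cL v^*$. If $W=P$ is homogeneous, then $v^*=a\lambda^{m-2}\Hm_P$. A subscript $0$ denotes the value at $t=0$.

\begin{proposition}\label{prop:box}
There are $c_*,T_0>0$ such that the following holds for $T\le T_0$ and $a\in[T,1]$. Consider the pairs $(\xi,K)$ in which $\xi\in E$, $|\xi|\le1$, the domain $K$ is $\alpha$-noncollapsed, and $T^{-1/2}K$ is the graph over $B_{2R_0}$ of a function $v$ with
\begin{equation}\label{eq:entry}
 \wn{v-v^*-\beta_0\xi}\le c_*\beta_0\quad\text{over }B_{2R_0}.
\end{equation}
On the set of these pairs there is a continuous map $V$ into $E$ with $|V-\xi|\le1$, such that $V=0$ implies:
\begin{enumerate}
\item[(a)] the origin is singular, $u(0)=T$, and $v=v^*+O(\beta)$ in $C^4_{\rm loc}$ as $\tau\to\infty$;
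\item[(b)] at every other point of the tube with $|y|\le\frac12T^{\gamma/2}$, either $z\cdot\nabla u<0$ or $\nabla W(y)\cdot\nabla_yu>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work at the times $\tau_i=\tau_0+iL$, where $L$ is a large constant chosen before $T_0$. A subscript $i$ denotes the value at $\tau_i$. Terms written $o(\cdot)$ are small uniformly in $i$ as $T\to0$. Since $a\ge\lambda^2$, errors of size $O(e^{-cD})$ are $o(\beta)$, even after multiplication by a power of $\lambda^{-1}$.

Let $\chi:\R\to[0,1]$ be a cutoff equal to one on $[-1,1]$ and supported in $(-2,2)$, and put $\chi_i=\chi(|y|/R_i)$. If $\widehat K_{\tau_i}$ is the graph of $v$ over $B_{2R_i}$, set
\[
 \xi_i=\Pi\big(\chi_i(v-v^*)\big),\qquad w_i=\chi_i(v-v^*-\xi_i).
\]
Let $(\mathrm H_i)$ be the statement that this graph exists, $|\xi_i|\le2\beta_i$, and $\wn{w_i}\le\beta_i$. For small $c_*$ and $T$, \eqref{eq:entry} gives $(\mathrm H_0)$ and $|\xi_0/\beta_0-\xi|\le\frac12$.

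\emph{One step.} Assume $(\mathrm H_i)$, and put $\bar v=\chi_iv=\chi_i(v^*+\xi_i)+w_i$. Since $\gamma(N-m)>\kappa$, we have
\[
 \|\bar v\|_y\le Ca\lambda_i^{m-2}\jb y^m,\qquad \|\bar v\|\le C\lambda_i^{\gamma m-2}.
\]
Apply Lemma~\ref{lem:step} on the balls $B_{D_i}(y_0)$ with $|y_0|\le R_i/2$, taking $\varepsilon=Ca\lambda_i^{m-2}D_i^m\jb{y_0}^m$. By \eqref{eq:exponents}, $\varepsilon=o(1)$ and
\begin{equation}\label{eq:quadratic}
 \frac{\varepsilon^2}{\beta_i\jb{y_0}^N}\le C\lambda_i^{\gamma(2m-N)-2-2m\kappa}=o(1).
\end{equation}
So between $\tau_i$ and $\tau_{i+1}$ the flow is a graph, with small norm, over the unrescaled ball $|y|\le\frac12\lambda_i^\gamma$. For large $L$ we have $2R_{i+1}+2\le\frac12e^{L/2}R_i$, so this ball contains the region needed at the next step. On that region the term $e^{L\cL}((1-\chi_i)(v^*+\xi_i))$ is exponentially small. Hence
\[
 v(\tau_{i+1})=v^*(\tau_{i+1})+e^{L\cL}\xi_i+e^{L\cL}w_i+o(\beta_i),
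\]
with the error measured in $\wn\cdot$. The quantity $\Pi w_i=\xi_i-\Pi(\chi_i\xi_i)$ is also exponentially small. Projecting and using Lemma~\ref{lem:linear}, we find
\[
 \xi_{i+1}=e^{L\cL}\xi_i+o(\beta_i),\qquad
 \wn{w_{i+1}}\le Ce^{\mu L}\beta_i+o(\beta_i),
\]
where $C$ is independent of $L$. Now $\beta_{i+1}=e^{(\mu+\kappa/2)L}\beta_i$. For large $L$ and small $T$ we therefore have $\wn{w_{i+1}}\le\beta_{i+1}$, and $\hat\xi_i=\xi_i/\beta_i$ satisfies
\begin{equation}\label{eq:expanding}
 \hat\xi_{i+1}=\mathcal E\hat\xi_i+\delta_i,\qquad
 \|\mathcal E^{-1}\|\le\tfrac12,\qquad |\delta_i|\le\tfrac14,
\end{equation}
where $\mathcal E=e^{L(\cL-\mu-\kappa/2)}|_E$. In particular $(\mathrm H_{i+1})$ holds if $|\hat\xi_{i+1}|\le2$.

\emph{The map $V$.} Put $\varpi_i=\prod_{l\le i}\chi(|\hat\xi_l|)$, where the product is zero from its first vanishing factor on. If $\varpi_i>0$, then $(\mathrm H_i)$ holds and $\delta_i$ is defined. Consider the Lyapunov--Perron series
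\[
 V=\hat\xi_0+\sum_{i\ge0}\varpi_i\,\mathcal E^{-i-1}\delta_i .
\]
Each term is continuous in $K$ by Lemma~\ref{lem:convergence}. The series converges uniformly, and $|V-\xi|\le\frac34$.

Suppose that $V=0$ and $\varpi_l=1$ for all $l<i$. Then \eqref{eq:expanding} gives
\[
 \hat\xi_i=-\sum_{l\ge i}\varpi_l\,\mathcal E^{i-l-1}\delta_l .
\]
So $|\hat\xi_i|\le\frac14$ and $\varpi_i=1$. By induction $(\mathrm H_i)$ holds for all $i$. Together with Lemma~\ref{lem:step} at the intermediate times, this proves (a).

\emph{Proof of} (b). At a point on one of the graphs just obtained, $z\cdot\nabla u<0$. This covers all points with $y=0$ and $z\ne0$.

For $0<|y|\le\frac12\lambda_0^\gamma$, choose $i$ with $\lambda_{i+1}^\gamma<2|y|\le\lambda_i^\gamma$. The points over $y$ that are reached by rescaled time $\tau_i$ lie on the graphs. To treat the later ones, drop the index $i$ and put $\hat y=y/\lambda$. On $B_D(\hat y)$ we have
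\[
 \nabla_yv=\frac a\lambda\Big(\nabla W(y)+O\big(\lambda D\lambda^{\gamma(m-2)}\big)+O\big(\lambda^{\gamma(N-1)}\big)\Big)+O(\beta R^N).
\]
The first error accounts for the variation of $\nabla W_*$ and the lower-order terms of $e^{-\lambda^2\Delta}W_*$. The second accounts for $W-W_*$, and the third for $\xi_i$ and $w_i$. We have $|\nabla W(y)|\ge c\lambda^{\gamma(m+m_1-1)}$ and $\beta R^N=a\lambda^{\gamma N-2-\kappa}$. Thus \eqref{eq:exponents} gives
\begin{equation}\label{eq:slope}
 \nabla_yv=a\lambda^{-1}\big(\nabla W(y)+o(|\nabla W(y)|)\big)\quad\text{on }B_D(\hat y).
\end{equation}

Let $e=\nabla W(y)/|\nabla W(y)|$. On this part of the graph, $e\cdot\nabla u=(2/\rho+o(1))\partial_ev$ in rescaled units. This is bounded below by a fixed power of $\lambda$, which dominates $e^{-c_0D}$. Lemma~\ref{lem:local} gives $e\cdot\nabla u>0$ at all later points over $y$.
\end{proof}

\begin{remark}\label{rem:typeII}
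Let $W=P$ be homogeneous. Applying Lemma~\ref{lem:local} and \eqref{eq:slope} in all directions gives $\nabla_yu=(2a/\rho)\nabla P+o(|y|^{m-1})$ as $y\to0$, at the later points over $y$. These include the points where $u$ is maximal on the fiber. By integration, this maximum equals $T+(2a/\rho)P(y)+o(|y|^m)$. Along a ray on which $P<0$, the curvature $H=1/|\nabla_yu|$ at these points is therefore comparable to $(T-t)^{-1+1/m}$. So the singularity is of Type~II.
\end{remark}

\subsection{The local modification}\label{sec:attach}

Let $f$ be as in Lemma~\ref{lem:flatten}, extended slightly beyond $\Omega$, and write $\Omega^c=\{f\ge c\}$. Fix a diffeomorphism $\Phi_*$ of $\R^{n+1}$, isotopic to the identity, that takes each $q$ to $x_q$ and is an isometry near $q$ in the coordinates \eqref{eq:chart}. It exists by the disc theorem; the orientation can be corrected by reflecting $z_1$. Near $x_q$ we use $(y,z)$ as Euclidean coordinates.

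Let $c_*$ be a critical value, and let $Q$ be the set of critical points on this level. Choose disjoint charts $\{|y|,|z|<4r_0\}$ about them. For a small $\varphi_0>0$, put $c=c_*+\varphi_0$ and $c'=c_*-\varphi_0$. Suppose we are given a compact smooth family of diffeomorphisms $\Phi_\bp$, equal to $\Phi_*$ near the critical points outside $\Omega^c$, such that
\[
 F=F_\bp=\Phi_\bp(\Omega^c)
\]
is mean convex. We transport $f$, the sets $\Omega^{c'}$ and $Q$, and the charts by $\Phi_\bp$ without changing notation. All objects below depend smoothly on $\bp$, and all constants are uniform in $\bp$.

Choose a vector field $X$ with $Xf>0$ away from the critical points. We require that $X$ is a positive multiple of $(\nabla W,-2z)$ in the charts, equals this field near $Q$, and satisfies $Xf=1$ near $\{f=c\}$. Let $d$ be the signed distance to $\partial F$, positive outside. By uniqueness of collars, we may change $\Phi_\bp$ near $\partial\Omega^c$, but not on it, so that
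\begin{equation}\label{eq:collar}
 d=c-f,\qquad X=-\nabla d\qquad\text{near }\partial F .
\end{equation}

For each $q\in Q$ with $k\ge1$, consider the sheet
\[
 \Gamma=\{z=0,\ |y|<4r_0,\ |W|<2\varphi_0\}.
\]
The field $X$ is tangent to $\Gamma$. We need three functions near $\Gamma$.

The first is a level function $\varphi$. It equals $c-f$ on $\Gamma$ and near $\partial F$, and equals $\varphi_0-W(y)$ near $q$. Thus $X\varphi<0$ on $\Gamma\setminus\{q\}$.

The second is a function $\zeta(y)$ with $X\zeta=0$, equal to zero for $|y|\le r_0$ and to one for $|y|\ge\frac72r_0$. To obtain it, note that $|\nabla W|$ is bounded below for $r_0\le|y|\le4r_0$. For small $\varphi_0$, a gradient line of $W$ in $\Gamma$ that meets $\{\frac32r_0\le|y|\le\frac72r_0\}$ is therefore short and crosses $\{W=0\}$ at one point $y_*$. Let $\zeta$ be a function of $|y_*|$ that rises from zero to one on $[2r_0,3r_0]$, and extend it by these constants.

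The third is
\[
 S=r^2+\omega^2\zeta^2,
\]
where $r$ is the Euclidean distance to $\Gamma$ and $\omega>0$ is a small constant. Let $\pi$ be the projection onto the normal space of $\Gamma$ at the nearest point. This space has dimension $j\ge2$, and
\begin{equation}\label{eq:S}
 D^2S=2\pi+O(\omega+r),\qquad
 \nabla\sqrt S=\frac{r\nabla r}{\sqrt S}+O(\omega),\qquad
 X\cdot\nabla S=O(S).
\end{equation}
Near $\partial F$ we also have $\pi\nabla d=O(r)$, by \eqref{eq:collar}. We work where $S<3\sigma$ and $-\varphi_0/2<\varphi<2\varphi_0$, with a small constant $\sigma<\omega^2/3$. This set stays away from the side $|y|=4r_0$ of $\Gamma$.

Finally, fix $\ell>0$ so small that on the box $\cB=\{|y|\le2\ell,\ |z|\le\ell\}$ the coordinates are Euclidean and
\[
 S=|z|^2,\qquad \varphi=\varphi_0-W,\qquad |W|\le\varphi_0/2,\qquad X=(\nabla W,-2z).
\]
Let $\cB_0=\{|y|<\ell,\ |z|<\ell\}$, and let $c_X,b_X$ be the constants of Lemma~\ref{lem:transverse} for $X$ on $\Omega^{c'}$.

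\begin{lemma}\label{lem:attach}
For every small $\varepsilon>0$ there is $\alpha>0$ with the following property. For $\Lambda\ge1/\varepsilon$, and $T$ small depending on $\varepsilon$ and $\Lambda$, there is a smooth family of mean convex domains $F'=F'_{\xi,\bp}$, where $\xi=(\xi_q)_{q\in Q}$ and $|\xi_q|\le1$, such that:
\begin{enumerate}
\item[(i)] $F'$ is $2\alpha$-noncollapsed, and $H$ has a positive lower bound independent of $\varepsilon,\Lambda,T$.
\item[(ii)] $F\cup Q\subset F'\subset\Int\Omega^{c'}$, and $X$ points strictly inward along $\partial F'$. As $\varepsilon\to0$, all points of $F'\setminus F$ are within $o(1)$ of $\partial F'$.
\item[(iii)] If $k=0$, then $\xi_q=(\xi',\xi'')\in\R^{n+1}\times\R$. The component of $F'$ at $q$ is the ball with center $x_q+\sqrt T\xi'/10$ and extinction time $T(1+\xi''/10)$.
\item[(iv)] If $k\ge1$, then $\xi_q\in E$, and $T^{-1/2}(F'\cap\cB)$ is the graph of
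\[
 v=v_0+\chi\big(|y|/2R_0\big)\big(v^*+\beta_0\xi_q-v_0\big),\qquad
 v_0=\rho\big(e^{\Lambda W(\sqrt Ty)/2}-1\big),
\]
where $a=\rho\Lambda T/2$.
\item[(v)] Inequality \eqref{eq:transverse} holds on $\partial F'$ outside the balls in {\rm(iii)} and the boxes $\cB_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The balls in (iii) need no discussion, so fix $q$ with $k\ge1$.

\emph{The profile.} Put $g_0(\varphi)=(1-\varphi/\varepsilon)^4$ for $\varphi\le d_1$, where $d_1<\varepsilon$ is very close to $\varepsilon$. Continue $g_0$ as a positive function with
\[
 -g_0'\ge g_0/\varepsilon,\qquad g_0+|g_0'|+|g_0''|\le\varepsilon\qquad(\varphi\ge d_1).
\]
To do so, let $b=-g_0'/g_0$, which equals $4/(\varepsilon-\varphi)$ up to $d_1$, level off to a constant, with $0\le b'\le b^2$ and $b\le8/(\varepsilon-d_1)$. The three quantities above are then $O(\varepsilon^{-4}(\varepsilon-d_1)^2)$.

Let $\tilde\chi$ be nonincreasing, equal to one for $\varphi\le\varphi_0/4$ and to zero for $\varphi\ge\varphi_0/2$. Let $g_1$ vanish for $\varphi\le\varphi_0/8$ and equal $\rho^2e^{\Lambda(\varphi_0-\varphi)}$ on $[\varphi_0/4,3\varphi_0/2]$. Beyond this interval, subtract a nondecreasing function from the exponential so that $g_1<0$ for $\varphi\ge7\varphi_0/4$. Set
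\[
 g=\tilde\chi g_0+Tg_1 .
\]
For small $T$ and $\varphi\ge d_1$,
\begin{equation}\label{eq:g}
 g'<0,\qquad g\le2\varepsilon|g'|,\qquad |g|+|g'|+|g''|\le C\varepsilon .
\end{equation}

Choose a function $\vartheta:[0,\infty)\to[0,1]$, smooth on $(0,\infty)$, with $\vartheta(S)=1-S^{1/4}$ for $S\le2\sigma$ and $\vartheta(S)=0$ for $S\ge3\sigma$. Define a domain by
\[
 d\le\varepsilon\vartheta(S)\quad\text{where }S>\sigma,\qquad\qquad
 \Psi:=S-g(\varphi)\le0\quad\text{where }S<2\sigma,
\]
and let it equal $F$ elsewhere. The two descriptions agree on their overlap. This is $F'$ before the correction in (iv).

Where $S\ge\sigma$, the boundary converges smoothly to $\partial F$ as $\varepsilon\to0$. So $H$ is bounded below there, and $X\cdot\nu>1/2$. On the rest of the boundary,
\[
 \nu=-\nabla\Psi/|\nabla\Psi|,\qquad H|\nabla\Psi|=\tr^\top D^2\Psi,
\]
where $\tr^\top$ is the trace over the tangent space.

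\emph{The part with $\varphi\le d_1$.} Here $\varphi=d$, $|g'|=4S^{3/4}/\varepsilon$ and $gg''=\frac34g'^2$. Since $\nabla^\top S=g'\nabla^\top d$,
\begin{equation}\label{eq:cusp}
 \tr^\top D^2\Psi=\tr^\top D^2S-3\big|\nabla^\top\sqrt S\big|^2+|g'|\big(\Delta_{\R^{n+1}}d-D^2d(\nu,\nu)\big).
\end{equation}
Choose a unit tangent vector $e$ such that $\nabla S$ and $\nabla d$ lie in the span of $\nu$ and $e$. As $\pi\nabla d=O(r)$, we have $|\pi\nu|^2+|\pi e|^2\le1+O(r)$. By \eqref{eq:S}, $|\nabla^\top\sqrt S|\le|\pi e|+O(\omega)$. So the first two terms in \eqref{eq:cusp} add up to at least
\[
 2j-2|\pi\nu|^2-3|\pi e|^2-O(\omega+r)\ge1-O(\omega+r).
\]
By \eqref{eq:collar} and \eqref{eq:S},
\begin{equation}\label{eq:cuspX}
 -X\cdot\nabla\Psi=\nabla d\cdot\nabla\Psi=|g'|+O(S)=(1+O(\varepsilon))|g'| .
\end{equation}
In particular $|\nabla\Psi|\ge|g'|/2$. Since $D^2d(\nabla d,\cdot)=0$, it follows that
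\[
 |g'||D^2d(\nu,\nu)|\le C|g'||\nabla S|/|\nabla\Psi|\le C\sqrt S .
\]
The mean convexity of $F$ bounds $\Delta_{\R^{n+1}}d$ below by some $c_1>0$. If $\omega$ and $\sigma$ were chosen small, we conclude that
\[
 H|\nabla\Psi|\ge\tfrac12+c_1|g'| .
\]
As $|\nabla\Psi|\le|\nabla S|+|g'|$, this gives a uniform lower bound for $H$.

If $|\nabla S|\le|g'|/2$, then \eqref{eq:cuspX} gives $X\cdot\nu>1/2$. Otherwise $|\nabla\Psi|^2\le CS\le C\varepsilon|g'|$. In that case $-X\cdot\nabla\Psi>2c_X|\nabla\Psi|^2$ for small $\varepsilon$, and so $X\cdot\nu>c_X/H$. Thus \eqref{eq:transverse} holds in both cases.

\emph{The part with $\varphi\ge d_1$.} By \eqref{eq:S} and \eqref{eq:g}, we have $|D^2\Psi|\le C$ and
\[
 \tr^\top D^2\Psi\ge2(j-1)-O(\omega+r+\varepsilon)\ge1 .
\]
On the boundary $S=g\le2\varepsilon|g'|$, so $|\nabla\Psi|^2\le C(S+g'^2)\le C\varepsilon|g'|$. Outside $\cB_0$ we have $X\varphi\le-c_2<0$. Therefore
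\[
 -X\cdot\nabla\Psi\ge c_2|g'|-CS\ge\tfrac12c_2|g'|>c_X|\nabla\Psi|^2
\]
for small $\varepsilon$. This proves (v). It also shows that $\nabla\Psi\ne0$ outside $\cB_0$.

In $\cB$ the domain is $\{|z|^2\le T\rho^2e^{\Lambda W}\}$, which rescales to the graph of $v_0$. There $-X\cdot\nabla\Psi=4|z|^2+|g'||\nabla W|^2>0$. Throughout this part $H\ge1/|\nabla\Psi|\ge1$.

\emph{Noncollapsing.} Consider a boundary point with $\varphi\ge\varphi_0/8$. Since $|D^2\Psi|\le C$, Taylor's formula shows that the two tangent balls of radius $|\nabla\Psi|/C\ge1/(CH)$ lie in $\{\Psi\le0\}$ and $\{\Psi\ge0\}$. Their radii are $O(\sqrt\varepsilon)$, so they stay in the region described by $\Psi$. As $T\to0$, the remaining part of the boundary, together with a fixed neighborhood of it, converges smoothly to a mean convex hypersurface independent of $\Lambda$. This gives a noncollapsing constant that depends on $\varepsilon$ but not on $\Lambda$ or $T$.

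\emph{The correction.} Now replace $v_0$ by the function $v$ in (iv). Over $B_{5R_0}$ both functions have norm $O(T^{\gamma m/2})=o(1)$. So the change preserves (i), after reducing $\alpha$ by a fixed factor. In this region $|\nabla W|\,|\nabla v|=o(\sqrt T)$, because $\gamma m>2$. The component $-2z$ therefore keeps $X$ pointing inward.

Finally, $F'\setminus F$ lies in an $O(\sqrt\varepsilon)$-neighborhood of $\partial F$, of $Q$, and of the compact sets $\Gamma\cap\{\zeta=0,\ 0\le\varphi\le7\varphi_0/4\}$. These sets have empty interior, and the rest of (ii) follows.
\end{proof}

The next lemma joins the region controlled by Proposition~\ref{prop:box} to the region controlled by Lemma~\ref{lem:transverse}.

\begin{lemma}\label{lem:outer}
Let $s\le1/b_X$. Suppose that $\Lambda$ is large depending on $\alpha$, that $T$ is then small, and that $K$ is sufficiently close to some $F'_{\xi,\bp}$. Then:
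\begin{enumerate}
\item[(a)] $\nabla W(y)\cdot\nabla_yu>0$ on $K\cap\cB\cap\{\frac12T^{\gamma/2}\le|y|\le\ell\}$;
\item[(b)] $X\cdot\nabla u>0$ on $\{u\le s\}$ outside the boxes $\cB_0$ and the components corresponding to the balls.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $y$ as in (a). Put $\lambda'=\sqrt Te^{\Lambda W(y)/2}$ and $e=\nabla W(y)/|\nabla W(y)|$. Over the ball of radius $\lambda'D_0$ about $y$, the tube is $o(1)$-close at scale $\lambda'$ to the cylinder of radius $\rho\lambda'$. On this ball, \eqref{eq:model} and \eqref{eq:exponents} show that $\nabla W$ differs from $\nabla W(y)$ by $o(|\nabla W(y)|)$.

The correction in Lemma~\ref{lem:attach}(iv) matters only where the rescaled distance to the origin is comparable to $R_0$. There, by \eqref{eq:quadratic}, its $C^1$ norm is $O(a\lambda_0^{m-2}R_0^{m-2}+\beta_0R_0^N)$. As in \eqref{eq:slope}, this is $o(a\lambda_0^{-1}|\nabla W(y)|)$. On the initial hypersurface over our ball we therefore have
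\[
 e\cdot\nabla u=(1+o(1))\,\Lambda\lambda'^2|\nabla W(y)| .
\]
Up to an arbitrarily small error this persists for nearby $K$, and such $K$ are $\alpha$-noncollapsed. Lemma~\ref{lem:local} now gives, at all points of the tube over $y$,
\[
 e\cdot\nabla u\ge\tfrac12\Lambda\lambda'^2|\nabla W(y)|,\qquad |z|+|\nabla u|\le C(\alpha)\lambda' .
\]
This proves (a).

Where $|y|=\ell$, it also gives
\[
 X\cdot\nabla u-c_X|\nabla u|^2\ge\lambda'^2\Big(\tfrac12\Lambda\min_{|y|=\ell}|\nabla W|^2-C(\alpha,c_X)\Big).
\]
The right side is positive for large $\Lambda$. Together with Lemma~\ref{lem:attach}(v), this is the boundary hypothesis of Lemma~\ref{lem:transverse} for the region in (b).
\end{proof}

\subsection{The initial domains}\label{sec:induction}

Let $c\ge0$ be a regular value of $f$. A \emph{family at level $c$} consists of the following data.
\begin{enumerate}
\item[(F1)] A finite product $B$ of closed Euclidean unit balls, and a smooth family of diffeomorphisms $\Phi_\bp$, $\bp\in B$. They are isotopic to the identity and equal $\Phi_*$ near the critical points outside $\Omega^c$, and each $F_\bp=\Phi_\bp(\Omega^c)$ is mean convex.
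\item[(F2)] An open neighborhood $\cU$ of $\{(\bp,F_\bp)\}$ among pairs $(\bp,K)$, on which $K$ is mean convex and $\partial K$ is a normal graph over $\partial F_\bp$. We denote by $\iota_{\bp,K}:\partial\Omega^c\to\partial K$ the map $\Phi_\bp$ followed by the normal graph map.
\item[(F3)] A continuous map $V$ on $\cU$ with $\bp-V(\bp,K)\in B$.
\end{enumerate}
We require that whenever $V(\bp,K)=0$, the conclusions of Theorems~\ref{thm:main} and~\ref{thm:asymptotics} hold for $K$ and $f|_{\Omega^c}$. We further require that the homeomorphism $h$ restrict on $\partial\Omega^c$ to a diffeomorphism isotopic to $\iota_{\bp,K}$.

If no critical value lies between two regular values, a family at one of them gives a family at the other. One simply composes with a diffeomorphism that moves points along the gradient lines of $f$.

\begin{proposition}\label{prop:induction}
There is a family at every regular level $c\ge0$.
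\end{proposition}
\begin{proof}
For $c>\max f$, take $B$ to be a point, $\Phi_\bp=\Phi_*$, and the empty domain. It remains to pass from a family at level $c=c_*+\varphi_0$ to one at level $c'=c_*-\varphi_0$. We use the notation of Subsection~\ref{sec:attach}.

\emph{Choice of scales.} Choose $s\in(0,1/b_X]$ so small that every $F_\bp$ flows smoothly on $[0,s]$, stays in the collar \eqref{eq:collar}, and satisfies $(\bp,(F_\bp)_s)\in\cU$.

By Lemma~\ref{lem:attach}(i), (ii) and (M1), the arrival time of $F'$ is $o(1)$ outside $F$ as $\varepsilon\to0$. By comparison, it converges uniformly to the arrival time of $F$. Lemma~\ref{lem:convergence} then gives $F'_s\to F_s$ smoothly, uniformly in all the parameters. Fix $\varepsilon$ so small that $s$ is a regular time of $F'$, that $\partial F'_s$ lies in the collar, and that $(\bp,F'_s)\in\cU$.

This fixes $\alpha$. Choose $\Lambda$ and then $T<s/2$ so that Proposition~\ref{prop:box} and Lemma~\ref{lem:outer} apply at every point of $Q$ with $k\ge1$.

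\emph{The new data.} The new parameters are $(\xi,\bp)$. Every trajectory of $X$ that starts on $\{f=c'\}$ enters $F$ or converges to a point of $Q$. By Lemma~\ref{lem:attach}(ii), it crosses $\partial F'$ exactly once. Conversely, every point of $\partial F'$ flows backward to $\{f=c'\}$. Sliding along these trajectories carries $\Omega^{c'}$ onto $F'$, and can be done without moving a neighborhood of any critical point. Composing with $\Phi_\bp$ gives the diffeomorphisms in (F1).

Let $\cU'$ be a neighborhood of the new family. We take it so small that \eqref{eq:entry} and Lemma~\ref{lem:outer} hold on it, that $X$ points inward along $\partial K$, and that $K_s$ has the properties just arranged for $F'_s$.

For $q\in Q$ with $k\ge1$, let $V_q(\xi_q,K)$ be the map of Proposition~\ref{prop:box}. For $k=0$, the corresponding component of $K$ is convex. By Huisken \cite{Hu}, it shrinks to a round point $x(K)$ at a time $T(K)$, and these depend continuously on $K$ by (M1). Put
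\[
 V_q=10\,\Big(\frac{x(K)-x_q}{\sqrt T},\ \frac{T(K)}T-1\Big).
\]
This equals $\xi_q$ for $K=F'_{\xi,\bp}$, so $|V_q-\xi_q|\le1$ if $\cU'$ is small. The map
\[
 V'(\xi,\bp,K)=\big((V_q)_{q\in Q},\ V(\bp,K_s)\big)
\]
is continuous by Lemma~\ref{lem:convergence} and satisfies (F3).

\emph{The singular points.} Suppose $V'=0$, and put $\mathcal C=K\setminus\Int K_s$. Each point of $Q$ is then singular at time $T$, with the required asymptotics.

We claim that at every other point of $\mathcal C$ there is a vector on which both $du$ and $df$ are positive. Outside the boxes $\cB_0$ and the convex components, $X$ is such a vector by Lemma~\ref{lem:outer}(b). On a convex component, $X=-2(x-x_q)$ works because $x_q$ lies inside each convex slice. In $\cB_0$, Proposition~\ref{prop:box}(b) and Lemma~\ref{lem:outer}(a) show that one of the vectors $(0,-z)$ and $(\nabla W,0)$ works. This proves the claim.

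In particular, $Q$ is the whole singular set up to time $s$. The later singular points are those of $K_s$, and they are as prescribed because $V(\bp,K_s)=0$.

\emph{The homeomorphism.} By the claim and a partition of unity, there is a smooth vector field $Y$ on $\mathcal C\setminus Q$ with $Yu>0$ and $Yf>0$. We may take $Y=X$ near $\partial\mathcal C$, and we extend $Y$ by $X$ outside $\mathcal C$.

Sliding the two boundary levels along $X$ gives a diffeomorphism $\Sigma:\{c'\le f\le c\}\to\mathcal C$. It preserves the oriented trajectories of $Y$ and is the identity near $Q$. Choose an increasing diffeomorphism $\psi_0:[c',c]\to[0,s]$ with $\psi_0(c_*)=T$. Apply Lemma~\ref{lem:equivalence} on $\mathcal C$ to the functions $\psi_0\circ f\circ\Sigma^{-1}$ and $u$. Composing with $\Sigma\circ\Phi_\bp$, we obtain a homeomorphism
\[
 h_1:\Omega^{c'}\setminus\Int\Omega^c\to\mathcal C,\qquad u\circ h_1=\psi_0\circ f,\qquad h_1(q)=x_q\quad(q\in Q).
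\]
On $\partial\Omega^c$ it equals $\iota_{\bp,K_s}$, by \eqref{eq:collar}. On $\partial\Omega^{c'}$ it is isotopic to the identification in (F2) for the new family, since $K$ is close to $F'$.

The old family provides $h_2:\Omega^c\to K_s$, whose boundary value is isotopic to $\iota_{\bp,K_s}$. Use this isotopy to change $h_1$, in a level-preserving way, on a collar $\{c-\eta\le f\le c\}$, so that $h_1=h_2$ on $\partial\Omega^c$. On $K_s$, the function $u$ is $s$ plus the arrival time of $K_s$. Hence $h_1$ and $h_2$ combine to give the required homeomorphism $\Omega^{c'}\to K$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:asymptotics}]
By Lemma~\ref{lem:flatten} and Proposition~\ref{prop:induction}, there is a family at level zero. The continuous map $\bp\mapsto\bp-V(\bp,F_\bp)$ takes $B$ into itself. By Brouwer's theorem, $V(\bp,F_\bp)=0$ for some $\bp$. The domain $K=F_\bp=\Phi_\bp(\Omega)$ has all the stated properties. For a homogeneous model, Proposition~\ref{prop:box}(a) is the expansion \eqref{eq:asymptotics}, since $N-\kappa>m$.
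\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:R3}]
The handlebody carries a Morse function that vanishes on the boundary and has one maximum, $g$ critical points of index two, and connected superlevel sets. Insert $J-g$ birth points, with germ $-|z|^2+y^3$, in product regions between its critical levels. We can do this so that, in order of increasing critical value, the $i$th critical point has germ $-|z|^2+y^2$ when $m_i$ is even and $-|z|^2+y^3$ when $m_i$ is odd. Multiplying the $y$-term by a suitable even power of $y$, as in the proof of Lemma~\ref{lem:flatten}, changes this germ to $-|z|^2+y^{m_i}$. Theorems~\ref{thm:main} and~\ref{thm:asymptotics} now apply. Each $K_t$ is homeomorphic to a superlevel set of the function, and is therefore connected.
\end{proof}

\end{document}
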